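\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\St}{\mathscr S}
\newcommand{\bC}{\mathbf C}
\newcommand{\ud}{\underline d}
\newcommand{\pa}{\partial}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clos}{clos}
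\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\title[Dynamical instability at general singular points]{Dynamical instability of minimal hypersurfaces\\ at general singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma_0\subset\R^{n+1}$ be a stationary hypersurface of multiplicity one which separates two phases. We construct a Brakke flow which starts continuously from $\Gamma_0$ and instantly leaves all singular points, except for a set of Hausdorff dimension at most $n-7$. This bound is sharp. In particular, when $n\le6$ \emph{every} singular point makes $\Gamma_0$ dynamically unstable. Nothing is assumed on the shape, multiplicity or uniqueness of the tangent cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brakke's formulation of mean curvature flow \cite{Bra} admits singular initial data, and its solutions need not be unique. A stationary varifold is always a constant solution. It is called \emph{dynamically unstable} if it is also the initial datum of a solution which moves, and \emph{dynamically stable} otherwise. Stuvard and Tonegawa introduced this notion in \cite{ST} and raised the following problem:
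\begin{equation}\tag{$\mathcal Q$}\label{Q}
\mbox{Determine the singularities which force a stationary $\Gamma_0$ to be dynamically unstable.}
\end{equation}
They proved instability when the blow-ups of $\Gamma_0$ at some point converge to a plane of multiplicity $Q\ge2$ at the rate $(\log(1/r))^{-\alpha}$, with $\alpha>1/2$. Motegi \cite{Mot} recently removed the rate: it suffices that, at a point of density larger than one, all tangent cones lie close to one fixed plane. Both proofs make a small hole in $\Gamma_0$ and show that it expands, and for this $\Gamma_0$ must be almost flat at every small scale.

We answer \eqref{Q} for hypersurfaces which separate two phases, completely if $n\le6$ and up to a set of codimension seven in general. The precise statement is Theorem \ref{t:main}.

\begin{theoremA}
Let $\Gamma_0$ be a stationary, closed, countably $n$-rectifiable set which is the common boundary of two phases. There is a Brakke flow, starting continuously from $\Gamma_0$, whose support at positive times contains no singular point of $\Gamma_0$ outside a set $\cA$ with the following properties:
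\begin{itemize}
\item[(1)] $\cA$ is empty if $n\le6$, and $\dim_\Ha\cA\le n-7$ otherwise;
\item[(2)] at each point of $\cA$, some tangent cone is non-flat, stable, and smooth outside a set of dimension at most $n-7$.
\end{itemize}
\end{theoremA}

Thus dynamically stable boundaries obey the same bound on the singular set as area minimizing ones. For comparison, the optimal bound for general stationary integral varifolds, announced in \cite{OAI} and not used here, is $n-1$. For two phases, Theorem A contains the theorems of \cite{ST} and \cite{Mot} in every dimension. Those theorems also allow three or more phases. In that case we obtain the conclusions of Theorem A only for $\Gamma_0$ counted with multiplicity two; see Remark \ref{r:open}.

We do not make holes. We push $\Gamma_0$ slightly to one side, let it flow, and prove that singular points repel every flow which is disjoint from $\Gamma_0$, uniformly in the initial distance (Theorem \ref{t:access}).

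One-sided flows have been used before in related problems. Ilmanen, Sternberg and Ziemer \cite{ISZ} obtained stable minimal hypersurfaces as long-time limits of level set flows. Wang \cite{Wang} constructed one-sided self-expanders for mean convex cones. Chodosh, Daniels-Holgate and Schulze \cite{CDS} showed that, for $2\le n\le6$, a hypersurface with an isolated singularity modeled on a smooth cone fattens if and only if the cone does. Here no such model is available, and the main difficulty is higher multiplicity. We borrow several ideas: placing a stable hypersurface between two disjoint minimal ones \cite{Ilm96}, treating their distance as a positive Jacobi field \cite{Sim87,Ilm96}, Ilmanen's weighted form of the avoidance principle (see \cite[Appendix C]{CCMS}), and smoothing by $n$-plurisubharmonic functions \cite{HL}.

Section \ref{s:notation} fixes terminology and lists the results we quote, and Section \ref{s:main} contains the precise statements. The flow is constructed in Section \ref{s:approx}. Sections \ref{s:dist}, \ref{s:sheet} and \ref{s:height} contain the estimates, which are combined in Section \ref{s:proof}.

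\section{Notation and terminology}\label{s:notation}

\subsection{Basic notation}
Open and closed balls in $\R^{n+1}$ are denoted $U_r(x)$ and $B_r(x)$. We write $x=(x',x_{n+1})$, and $D_r(x')$ is an open ball in $\R^n$. The center is omitted when it is the origin. For a symmetric matrix $X$ and a hyperplane $S$, $\tr_SX$ is the trace of $X$ on $S$, and $\tr_nX:=\min_S\tr_SX$. Hyperplanes are identified with the orthogonal projections onto them. A set of negative dimension is empty.

\subsection{Stationary varifolds}
A \emph{stationary varifold} is always an integral $n$-varifold in an open subset of $\R^{n+1}$; see \cite{All,Sim}. We write $\spt V$ for $\spt\|V\|$, $\Reg V$ for the set of points near which $\spt V$ is a smooth embedded hypersurface, and $\Sing V$ for the rest of the support. The density ratio $\Theta_V(x,r):=\|V\|(U_r(x))/(\omega_nr^n)$ is non-decreasing in $r$. Stationary varifolds with density ratios at most $\Lambda$ form a compact class, in which convergence implies local Hausdorff convergence of the supports. A stationary varifold supported in a connected smooth hypersurface is an integer multiple of it (constancy theorem).

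A non-zero stationary cone is \emph{flat} if it is a multiple of a hyperplane, and \emph{symmetric} if it is invariant along a subspace of dimension at least $n-6$. For $n\le6$ every cone is symmetric. Fix a metric inducing varifold convergence in $U_1$. We call $V$ \emph{$\delta$-symmetric in $U_r(x)$} if its image under $y\mapsto(y-x)/r$ has distance less than $\delta$ from a symmetric cone.

We denote by $\St$ the class of stationary varifolds $V$ such that $\dim_\Ha\Sing V\le n-7$ and $\Reg V$ is stable, meaning that $\int|A|^2\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C^1_c(\Reg V)$. A symmetric cone in $\St$ is regular at the origin, hence flat.

We use the following known results, for $n\ge2$.

\begin{itemize}
\item[(F1)] \cite{SW}, \cite[Theorem 4]{Wh10}. Let a connected smooth minimal hypersurface $\Sigma$ divide an open set into two sides. Suppose that $V$ \emph{does not cross} $\Sigma$, that is, $V$ is the sum of two stationary varifolds supported in the two closed sides. Then $\Sigma$ is either disjoint from $\spt V$ or an open subset of it.

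\item[(F2)] \cite{Ilm96}. If the supports of two stationary varifolds meet in an $\Ha^{n-2}$-null set, they are disjoint. Also, by a cut-off argument, if $X$ is closed and $\Ha^{n-2}$-null and $\Sigma$ is open and closed in $\spt V\setminus X$, then $V\mres\Sigma$ is stationary.

\item[(F3)] \cite{SS}. The class $\St$ is closed under varifold convergence, and contains the locally area minimizing boundaries. Near a regular point of the limit, the supports of a convergent sequence in $\St$ are finite unions of disjoint graphs which converge smoothly.

\item[(F4)] \cite{CN,NV}. The points of $\spt V$ with no symmetric tangent cone form a set of dimension at most $n-7$. If $n\ge7$ and $V$ has density ratios at most $\Lambda$ in $U_{2R}$, the points of $\spt V\cap U_R$ at which $V$ is $\delta$-symmetric at no radius in $[\rho,R]$ can be covered by $C(n,\Lambda,\delta)(R/\rho)^{n-7}$ balls of radius $\rho$.
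\end{itemize}

\subsection{Brakke flow}
As in \cite{ST}, a \emph{Brakke flow} in an open set $U$ is a family $\{V_t\}_{t\ge0}$ of $n$-varifolds which for a.e.\ $t$ are integral and have generalized mean curvature $h$, and which satisfy
\begin{gather}
\|V_s\|(U)+\int_0^s\!\!\int|h|^2\,d\|V_t\|\,dt\le\|V_0\|(U),\label{e:diss}\\
\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|h|^2+h\cdot\nabla\phi+\pa_t\phi\big)\,d\|V_t\|\,dt\label{e:brakke}
\end{gather}
for all $s>0$, $0\le t_1<t_2$ and $0\le\phi\in C^1_c(U\times[0,\infty))$. It has \emph{fixed boundary} $\Sigma$ if $\clos(\spt V_t)\setminus U=\Sigma$ for all $t$.

\subsection{Set flows}
Let $O$ be open. A relatively closed set $\K\subset O\times[0,T]$, with time slices $K_t$, is a \emph{set flow} if
\begin{equation}\label{e:setflow}
\pa_tf\ge\tr_nD^2f\qquad\mbox{at }(y,t_0)
\end{equation}
whenever $t_0>0$ and the restriction of a smooth $f$ to $\K\cap\{t\le t_0\}$ has a local maximum at $(y,t_0)$. If $\nabla f\neq0$ there, then $\pa_tf\ge\tr_SD^2f$ for $S=(\nabla f)^\perp$: apply \eqref{e:setflow} to $e^{Mf}$ and let $M\to\infty$. Set flows obey the comparison principle with shrinking spheres and with smooth graphical sub- and supersolutions of mean curvature flow. The closure of $\bigcup_t\spt V_t\times\{t\}$ for a Brakke flow is a set flow; see \cite{HW}.

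We call $\K$ \emph{receding} if $K_t\subset K_s$ for $s\le t$. A closed set $Z$ is \emph{static} if $Z\times[0,1]$ is a set flow. Supports of stationary varifolds are static. Static sets are the $(n,0)$-sets of White, who proved the following.

\begin{itemize}
\item[(F5)] \cite{Wh16}. If a static set lies in a closed side of a connected smooth minimal hypersurface $\Sigma$ and meets $\Sigma$, then it contains $\Sigma$.
\end{itemize}

Given set flows $\K^j$ on $[0,T_j]$ with $T_j\to\infty$, their \emph{limit set} consists of all subsequential limits of points $y_j\in K^j_{t_j}$ with $t_j\to\infty$.

\begin{lemma}\label{l:static}
\begin{itemize}
\item[(a)] Limit sets are static.
\item[(b)] If an open ball is disjoint from a static set $Z$ and its boundary contains $z\in Z$, then every blow-up of $Z$ at $z$ contains the tangent hyperplane of the ball.
\item[(c)] Let $Z$ be static in $O$ and $d=\dist(\cdot,Z)$. For every hyperplane $S$ we have $\tr_SD^2(d^{-n})\ge0$ in $\{0<d<\dist(\cdot,\pa O)\}$, in the sense of distributions. Hence mollifications $f$ of $d^{-n}$ satisfy $\tr_nD^2f\ge0$.
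\end{itemize}
\end{lemma}

\begin{proof}
(a) The limit set $Z$ is closed by a diagonal argument. Suppose that $f|_Z$ has a strict maximum over $B_\rho(z)$ at $z=\lim y_j$, with $\tr_nD^2f(z)>\lambda>0$. The maximum points of $f+\lambda(t-t_j)$ on $\K^j\cap(B_\rho(z)\times[t_j-1,t_j])$ converge to $z$ and have times $t_j-o(1)$. This contradicts \eqref{e:setflow}.

(b) The blow-up is static by (a) and lies in a half-space, so (F5) applies.

(c) Since $d$ is locally semiconcave, it suffices to consider a point $x$ where it is twice differentiable. Let $e=\nabla d(x)$ and $X=D^2d(x)$. Then $Xe=0$ and $X\le{\rm I}/d(x)$. The function $z\mapsto d(z+d(x)e)$ is maximal on $Z$ at the point nearest to $x$, so $\tr X\le0$. With $g=|Se|$ and a suitable orthonormal basis $e_1,\dots,e_n$ of $e^\perp$,
\[
\tr_SX=(1-g^2)\tr X+g^2\sum_{i\ge2}X(e_i,e_i)\le(n-1)g^2/d .
\]
Thus $\tr_SD^2(d^{-n})=nd^{-n-2}\big((n+1)g^2-d\tr_SX\big)\ge0$.
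\end{proof}

\section{Main results}\label{s:main}

We keep the standing assumptions of \cite{ST}, and drop the two hypotheses made there on the singular point.

\begin{assumption}\label{ass}
Let $n\ge1$ and $N\ge2$. We suppose the following.
\begin{itemize}
\item[(A1)] The domain $U\subset\R^{n+1}$ is bounded, strictly convex and of class $C^2$.
\item[(A2)] The set $\Gamma_0$ is closed in $U$, countably $n$-rectifiable and of finite $\Ha^n$-measure.
\item[(A3)] $U\setminus\Gamma_0$ is the disjoint union of non-empty open sets $E_{0,1},\dots,E_{0,N}$.
\item[(A4)] The set $\pa\Gamma_0:=\clos\Gamma_0\setminus U$ is non-empty, and each of its points lies in the closure of $\clos E_{0,i}\setminus(U\cup\pa\Gamma_0)$ for at least two values of $i$.
\item[(A5)] The reduced boundaries $\pa^*E_{0,i}$ cover $\Ha^n$-almost all of $\Gamma_0$.
\item[(A6)] The multiplicity one varifold of $\Gamma_0$ is stationary and has support $\Gamma_0$.
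\end{itemize}
\end{assumption}

\begin{theorem}\label{t:main}
Let Assumption \ref{ass} hold. Set $m=1$ if $N=2$, and $m=2$ if $N\ge3$. There are a Brakke flow $\{V_t\}_{t\ge0}$ with fixed boundary $\pa\Gamma_0$, supported in $\conv(\clos\Gamma_0)$, and a set $\cA\subset\Sing\Gamma_0$ such that:
\begin{itemize}
\item[(i)] $\lim_{t\to0^+}\|V_t\|=\|V_0\|=m\,\Ha^n\mres\Gamma_0$;
\item[(ii)] $\spt V_t\cap\Sing\Gamma_0\subset\cA$ for all $t>0$;
\item[(iii)] $\dim_\Ha\cA\le n-7$, and $\Gamma_0$ has a non-flat tangent cone in $\St$ at every point of $\cA$;
\item[(iv)] if $\Sing\Gamma_0\ne\cA$, then $\|V_t\|(U)<\|V_0\|(U)$ for all $t>0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c:main}
Let Assumption \ref{ass} hold with $N=2$. In each of the following cases there is a Brakke flow with fixed boundary which starts continuously from $\Ha^n\mres\Gamma_0$ and has strictly smaller mass at all positive times:
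\begin{itemize}
\item[(a)] $n\le6$ and $\Gamma_0$ has a singular point;
\item[(b)] $n\ge7$ and $\dim_\Ha\Sing\Gamma_0>n-7$;
\item[(c)] at some singular point, each tangent cone is either flat or not in $\St$.
\end{itemize}
\end{corollary}

By (F3), non-flat cones in $\St$ of bounded density stay at a definite distance from the flat ones. Hence, for $N=2$, case (c) includes the hypotheses of \cite{ST} and \cite{Mot}.

\begin{remark}
The bound $n-7$ is sharp. Let $U=U_1$ and let $\Gamma_0$ be the product of the Simons cone with $\R^{n-7}$. Its complement is foliated by minimal hypersurfaces \cite{BDG}. By comparison with the leaves, a Brakke flow starting from $\Gamma_0$ and supported in $\conv(\clos\Gamma_0)$ stays in $\Gamma_0$. If its boundary is fixed, the constancy theorem shows that it is constant.
\end{remark}

\begin{remark}\label{r:open}
Two cases of \eqref{Q} remain open. For $N\ge3$ our flow starts with multiplicity two, so we do not recover the results of \cite{ST,Mot} in that case. We do not expect Corollary \ref{c:main}(a) to hold for $N\ge3$, since triple junctions can be minimizing. For $n\ge7$, we do not know whether a point of $\cA$ can also have a flat tangent cone. Such a point would be a counterexample to the uniqueness of tangent cones.
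\end{remark}

Theorem \ref{t:main} follows from a local statement in which phases play no role.

\begin{definition}
Let $V$ be a stationary varifold. A point $x_0\in\spt V$ is \emph{accessible} if there are $r_0,T>0$ and set flows $\K^j$ in $U_{r_0}(x_0)\times[0,T]$, all of whose slices are disjoint from $\spt V$, such that $\dist(x_0,K^j_T)\to0$.
\end{definition}

\begin{theorem}\label{t:access}
Let $V$ be a stationary varifold with multiplicity one almost everywhere, and let $\cA$ be the set of its accessible singular points. Then $\dim_\Ha\cA\le n-7$, and $V$ has a non-flat tangent cone in $\St$ at every point of $\cA$.
\end{theorem}

Regular points are accessible by translates of $\spt V$. So for $n\le6$ a point is regular if and only if it is accessible.

The proof runs as follows. At an accessible point, we find arbitrarily large $\ell$ and a flow which stays at distance between $e^{-2\ell}$ and $e^{-\ell}$ from the point for a time $\ell^{-1/2}$. At scales below $\ell^{-4/5}$, this is long enough for any instability to push the flow away. A sheeting theorem then shows that the tangent cones along those scales belong to $\St$. If one of them is flat, its sheets are exponentially close to each other. We propagate this closeness over a fixed distance in about $\ell^{4/5}$ steps, losing a constant factor at each step. Since $\ell^{4/5}\ll\ell$, this contradicts the multiplicity one assumption.

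\section{One-sided approximation}\label{s:approx}

\begin{proposition}\label{p:flow}
Under Assumption \ref{ass}, there is a Brakke flow with fixed boundary $\pa\Gamma_0$, supported in $H:=\conv(\clos\Gamma_0)$, which satisfies Theorem \ref{t:main}(i) and such that all points of $\Gamma_0\cap\spt V_t$ are accessible for $t>0$.
\end{proposition}

\begin{proof}
Let $I=\{1\}$ if $N=2$, and $I=\{1,\dots,N\}$ otherwise. Put $E=\bigcup_{i\in I}E_{0,i}$ and $d=\dist(\cdot,\Gamma_0)$. By (A5),
\[
\sum_{i=1}^N\|\nabla\chi_{E_{0,i}}\|=2\,\Ha^n\mres\Gamma_0,\qquad\sum_{i\in I}\|\nabla\chi_{E_{0,i}}\|=m\,\Ha^n\mres\Gamma_0 .
\]

\emph{Initial data.} Exhaust $U$ by homothetic copies $\Omega_j\Subset U$ with $\Ha^n(\Gamma_0\cap\pa\Omega_j)=0$. By (A4), we may assume that $\pa\Omega_j$ meets both $E$ and $\Gamma_0$. For compact rectifiable sets with a lower density bound, Minkowski content and Hausdorff measure agree \cite[Theorem 2.104]{AFP}. Hence
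\[
\limsup_{\eps\to0}\eps^{-1}|\{d<\eps\}\cap\Omega_j|\le2\,\Ha^n(\Gamma_0\cap\Omega_j).
\]
Lower semicontinuity of the total variation, applied to $\chi_{E_{0,i}}\min\{1,d/\eps\}$, gives
\[
\liminf_{\eps\to0}\eps^{-1}|\{d<\eps\}\cap E_{0,i}\cap\Omega_j|\ge\|\nabla\chi_{E_{0,i}}\|(\Omega_j).
\]
Summing over $i$, we see that each of these lower limits is a limit and that equality holds. By the coarea formula, there are arbitrarily small $\eps_j$ for which $\Gamma^j:=\{d=\eps_j\}\cap E\cap\Omega_j$ is countably rectifiable and
\begin{equation}\label{e:mass}
\Ha^n(\Gamma^j)\le m\,\Ha^n(\Gamma_0)+1/j .
\end{equation}
We take $\eps_j<\frac14\dist(\Omega_j,\pa U)$, different from the countably many local extreme values of $d|_{\pa\Omega_j}$. Let $F_j=\{d>\eps_j\}\cap E\cap\Omega_j$. The set $\pa\Gamma^j$ is non-empty for small $\eps_j$. Each of its points is a limit of points of $\pa\Omega_j$ with $d>\eps_j$, and of points of $\pa\Omega_j$ with $d<\eps_j$. So $\Gamma^j$ and the two phases $F_j$, $\Omega_j\setminus(F_j\cup\Gamma^j)$ satisfy (A1)--(A4) in $\Omega_j$.

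By \cite[Theorems 2.2 and 2.3]{ST19}, there is a Brakke flow $V^j_t$ in $\Omega_j$, supported in $\conv(\clos\Gamma^j)$, with $\|V^j_0\|=\Ha^n\mres\Gamma^j$. There are also sets $F_j(t)$, continuous in $L^1$, with $F_j(0)=F_j$ and $\|\nabla\chi_{F_j(t)}\|\le\|V^j_t\|$. In particular, $\chi_{F_j(t)}$ keeps its initial value on any ball which the flow has not yet met.

\emph{Avoidance.} We claim that $d>\eps_j/2$ on $\spt V^j_t$. By strict convexity, the closure of the space-time support meets $\pa\Omega_j$ only where $d=\eps_j$. Let $f$ be a fine mollification of $d^{-n}$. If the claim fails, then for small $\lambda>0$ there is a first time at which $f-\lambda t$ reaches the value $(3\eps_j/4)^{-n}$ on the space-time support. (The support cannot jump, by comparison with spheres.) This happens at a positive time and inside $\Omega_j$. Then \eqref{e:setflow} and Lemma \ref{l:static}(c) give $-\lambda\ge0$, a contradiction. It follows that $F_j(t)$ stays away from $\Gamma_0$, and so
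\begin{equation}\label{e:per}
\sum_{i\in I}\|\nabla\chi_{F_j(t)\cap E_{0,i}}\|\le\|V^j_t\| .
\end{equation}

\emph{The limit.} By the compactness theorem \cite[\S7]{Ilm94}, along a subsequence $\|V^j_t\|\to\|V_t\|$ for every $t$, where $V_t$ is integral for a.e.\ $t$, satisfies \eqref{e:brakke} and is supported in $H$. By the previous step, the points of $\Gamma_0\cap\spt V_t$ are accessible for $t>0$.

If $t_k\to0$ and $j_k\to\infty$, comparison with spheres shows that $F_{j_k}(t_k)\cap E_{0,i}\to E_{0,i}$ in $L^1$ for $i\in I$. By \eqref{e:per} and a diagonal argument, $\|V_0\|$ and every limit of $\|V_t\|$ as $t\to0$ are at least $m\,\Ha^n\mres\Gamma_0$. By \eqref{e:mass} they have no larger total mass. This proves (i), and \eqref{e:diss} follows by lower semicontinuity.

Finally, $H\cap\pa U=\pa\Gamma_0$. Let $x\in\pa\Gamma_0$ and $\rho>0$. By (A4), there are closed balls $B'\subset E_{0,i}$ and $B''\subset E_{0,i'}$ in $U_\rho(x)\setminus H$, with $i\in I$ and $i'\ne i$. For large $j$ and all $t$, the set $F_j(t)\cap E_{0,i}$ contains $B'$ and misses $B''$. By \eqref{e:per} and the relative isoperimetric inequality, $\|V_t\|(\conv(B'\cup B''))>0$. Hence the boundary is fixed.
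\end{proof}

\section{Distance estimates}\label{s:dist}

From now on $n\ge2$. This is enough for Theorem \ref{t:access}, because the case $n=1$ follows by taking products with $\R$.

All estimates in this section come from the next inequality. Let $G(y)$ be a smooth field of positive definite symmetric matrices, and let $F(y,\xi)=(\xi\cdot G(y)\xi)^{1/2}$.

\begin{lemma}\label{l:two}
Let $\Gamma$ be static, $\K$ a set flow and $\psi$ smooth. Suppose that $\Phi=F(y,y-x)-\psi(y,t)$ has a local minimum on $\Gamma\times\K$ at a point with $0<t<T$ and $\xi:=y-x\ne0$. Put $p=D_\xi F$, $\hat p=p/|p|$, $q=D_yF-\nabla\psi$ and $S=(p+q)^\perp$, and assume $|q|\le|p|/2$. Then there are an orthonormal basis $v_i$ of $S$ and vectors $w_i=\alpha_i\hat p+O(|q|^2/|p|^2)$, with $\alpha_i=O(|q|/|p|)$, such that
\begin{equation}\label{e:two}
\pa_t\psi\ge\tr_SD^2\psi-\sum_{i=1}^n\frac{d^2}{ds^2}\Big|_{s=0}F(y+sv_i,\xi+sw_i).
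\end{equation}
If $G={\rm I}$ near $y$, the sum is at most $C|\nabla\psi|^4/|\xi|$.
\end{lemma}

\begin{proof}
We have $D_x\Phi=-p$ and $D_y\Phi=p+q$. Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets $\Gamma$ and $\K$. For each $\eta>0$ it gives matrices $X,Y$ which, paired with $D_x\Phi$ and $D_{y,t}\Phi$, lie in the closed superjets of these functions, and which satisfy $X\oplus Y\le D^2\Phi+\eta(D^2\Phi)^2$. The set flow inequalities read $\tr_{p^\perp}X\ge0$ and $\tr_SY\ge-\pa_t\psi$.

Let $R$ be the rotation in the plane of $p$ and $p+q$ which takes $S$ to $p^\perp$, and put $w_i=v_i-Rv_i$. These vectors have the stated form. Evaluate the matrix inequality on $(Rv_i,v_i,0)$, sum over $i$ and let $\eta\to0$ to obtain \eqref{e:two}. In the Euclidean case only the components of $w_i$ orthogonal to $\hat p=\xi/|\xi|$ contribute to the sum.
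\end{proof}

\begin{lemma}\label{l:near}
Let $R_j,T_j\to\infty$ and $0<b_j\le1$. Let $\Gamma_j$ be static in $U_{R_j}$, and let $\K^j$ be a receding set flow in $U_{R_j}\times[0,T_j]$ disjoint from $\Gamma_j$. Let $Y$ be the set of subsequential limits of points $x_j\in\Gamma_j$ such that $\dist(x_j,K^j_{t_j})=o(b_j)$ for some $t_j\to\infty$. Then $Y$ is static.
\end{lemma}

\begin{proof}
The set $Y$ is closed. If it is not static, there are $z=\lim x_j\in Y$, $\rho,\lambda>0$ and a smooth $f$ with $\tr_nD^2f\ge2\lambda$ in $B_\rho(z)$, $f(z)>0$, and $f<0$ on $Y\cap\pa B_\rho(z)$. For large $M$, choose a smooth $\theta\le0$ on $[-M,0]$ with $\theta'\le\lambda$, $\theta(-1)=0$, and $\theta<-\max f$ at both endpoints. Put $g=f(y)+\theta(t-t_j)$.

Let $\eps_j>0$ be the largest number such that $|y-x|\ge\eps_jg_+^2$ for all $x\in\Gamma_j$ and all $(y,t)\in\K^j\cap(B_\rho(z)\times[t_j-M,t_j])$. Testing with $x_j$ at time $t_j-1$ gives $\eps_j=o(b_j)$. Equality holds at a point where $g>0$. These points accumulate in $Y\cap\{f\ge0\}$, so they are interior for large $j$. Lemma \ref{l:two} gives $2\lambda\eps_jg\ge4\lambda\eps_jg-C\eps_j^3g^2$, which is false for large $j$.
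\end{proof}

Given $\Gamma=\spt V$ and a set flow $\K$, we put
\[
\ud(x,s,t):=\dist\big(\Gamma\cap B_s(x),K_t\big).
\]
Where $V$ is almost a cone, a lower bound for $\ud$ spreads to a larger ball.

\begin{proposition}\label{p:spread}
There is $C_0=C_0(n,\Lambda)$ with the following property. Let $V$ be stationary in $U_{C_0s}(x)$, with $x\in\spt V$, density ratios at most $\Lambda$, and
\[
\Theta_V(x,C_0s)-\Theta_V(x,s/C_0)\le1/C_0 .
\]
Let $\K$ be a receding set flow in $U_{C_0s}(x)\times[0,C_0s^2]$ disjoint from $\spt V$. Then
\[
\ud(x,2s,C_0s^2)\ge C_0^{-1}\min\{\ud(x,s,0),s\}.
\]
\end{proposition}

\begin{proof}
Take counterexamples with $x=0$, $s=1$ and $C_0=j$. The varifolds subconverge to a cone $\bC$. Apply Lemma \ref{l:near} with $b_j=\min\{\ud(0,1,0),1\}$. The resulting static set $Y\subset\spt\bC$ meets $B_2$. It misses $U_1$, because the flows recede. Let $z\in Y$ be nearest to the origin. By Lemma \ref{l:static}(b), the support of a tangent cone to $\bC$ at $z$ contains $z^\perp$. This tangent cone is invariant in the direction $z$, so its support is $\R^{n+1}$, which is absurd.
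\end{proof}

Next we show that an unstable limit, of any multiplicity, makes the distance grow exponentially.

\begin{proposition}\label{p:stable}
Let $R_j,T_j\to\infty$. Let $V_j\to W$ be stationary in $U_{R_j}$, and let $\K^j$ be receding set flows in $U_{R_j}\times[0,T_j]$ with $\dist(\spt V_j,K^j_0)\ge e^{-o(T_j)}$. Let $\Sigma\subset\Reg W$ be open, and suppose that each point of $\Sigma$ is a subsequential limit of points of $K^j_{T_j}$. Then $\Sigma$ is stable.
\end{proposition}

\begin{proof}
Otherwise there are a smooth domain $D\Subset\Sigma$, a function $\beta\in C_c^\infty(D)$ with $0\le\beta<1$, and $\lambda>0$ such that a positive Dirichlet eigenfunction on $D$ solves
\[
\Delta\varphi+\beta|A|^2\varphi=3\lambda\varphi .
\]
Choose $c>0$ with $2c\le\varphi$ and $2c\beta|A|^2\le\lambda\varphi$ on $\spt\beta$. Take a closed normal tube over $\clos D$ which meets $\spt W$ only in $\clos D$. Extend $\varphi$, $\beta$ and the tangential projection $P$ to the tube, constantly along normals. Let $\zeta$ be the distance to $\clos D$. For a large $M$ to be chosen, put
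\[
G={\rm I}-\beta P,\qquad f=\varphi-c+M\zeta^2,\qquad\chi(f)=\frac{f_+^2}{f_++c}.
\]
The function $\chi$ is convex, and $f-c\le\chi/\chi'\le f$ for $f>0$. Let $\theta_j(t)$ be $e^{\lambda t}$ times a non-increasing cut-off which equals $1$ on $[0,T_j-1]$ and vanishes at $T_j$.

Let $\eps_j>0$ be the largest number such that $F(y,y-x)\ge\eps_j\theta_j(t)\chi(f(y))$ for all $x\in\spt V_j$ and all $(y,t)\in\K^j$ with $y$ in the tube. Testing at time $T_j-1$ near a maximum point of $\varphi$, we get $\eps_je^{\lambda T_j}\to0$ along a subsequence. Consider a point of equality. There $f>0$, $t<T_j$ and $\eps:=\eps_j\theta_j(t)\to0$. Also $t>0$, since $\eps_j\le e^{-\lambda T_j}$. As $|y-x|\to0$, we may assume that $y\to\bar y\in D$ with $\varphi(\bar y)\ge c$. So Lemma \ref{l:two} applies. Denoting the sum in \eqref{e:two} by $\mathcal E$, we get
\begin{equation}\label{e:contact}
\lambda\,\chi/\chi'\ge\tr_SD^2f-\mathcal E/(\eps\chi').
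\end{equation}

Assume that $S$ converges. Let $\nu$ be a unit normal to $\Sigma$ at $\bar y$, and let $\vartheta=\lim|S\nu|$. Below, $C$ does not depend on $M$. We have
\[
\lim\tr_SD^2f\ge\Delta\varphi-C\vartheta+2M\vartheta^2 .
\]
We claim that
\begin{equation}\label{e:error}
\limsup\,\mathcal E/(\eps\chi')\le-\beta|A|^2\lim(\chi/\chi')+C\vartheta .
\end{equation}
If $\bar y\notin\spt\beta$, then $\mathcal E/(\eps\chi')\le C\eps^2(\chi')^3/\chi\to0$.

If $\bar y\in\spt\beta$, then $\chi$ and $\chi'$ are bounded below. Since $\nabla(M\zeta^2)\to0$, we have $|q|\le C\eps$. We may assume that $v_i$ and $\hat p$ converge, that $w_i/\eps\to\bar\alpha_i\hat p$ with $|\bar\alpha_i|\le C$, and that $\xi/\eps\to\bar\xi$. Here $\bar\xi$ is the positive multiple of $G^{-1}\hat p$ with $F(\bar y,\bar\xi)=\chi$. By homogeneity,
\[
\mathcal E/\eps\to\sum_i\frac{d^2}{ds^2}\Big|_{s=0}F(\bar y+sv_i,\bar\xi+s\bar\alpha_i\hat p).
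\]
The right side is a Lipschitz function of the orthonormal frame $(v_i,\hat p)$. When $\hat p=\pm\nu$, the function being differentiated equals
\[
(\chi+s\bar\alpha_i)\big(1-\beta s^2|Av_i|^2+O(s^3)\big)^{1/2},
\]
and the sum is $-\chi\beta|A|^2$. This proves \eqref{e:error}.

Since $\varphi-2c\le\lim\chi/\chi'\le\varphi$ at $\bar y$, \eqref{e:contact} now gives
\[
\lambda\varphi\ge3\lambda\varphi-2c\beta|A|^2-C\vartheta+2M\vartheta^2\ge2\lambda\varphi-C^2/(8M).
\]
As $\varphi(\bar y)\ge c$, this is false for large $M$.
\end{proof}

\section{A sheeting theorem}\label{s:sheet}

A \emph{disc of radius $s$ centered at $y$} is a set which, in some orthonormal coordinates with origin $y$, is the graph of a solution $\sigma\colon D_s\to\R$ of the minimal surface equation with $\sigma(0)=0$ and $|\nabla\sigma|\le1/10$. Given $V$, we call $y$ \emph{$s$-free} if some such disc is disjoint from $\spt V$.

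\begin{theorem}\label{t:sheet}
There are $\delta\in(0,1)$ and $L\ge1/\delta$, depending on $n$ and $\Lambda$, with the following property. Let $V$ be stationary in $U_{Ls}(y)$ with density ratios at most $\Lambda$. Let $\K$ be a receding set flow in $U_{Ls}(y)\times[0,t]$ with $y\in K_t$ and $\dist(\spt V,K_0)\ge a>0$. If $V$ is $\delta$-symmetric in $U_{s/\delta}(y)$ and
\[
t\ge Ls^2\log(2+s/a),
\]
then $y$ is $s$-free.
\end{theorem}

The theorem is trivial for $s<a$, and we prove it by induction on the scale. We begin with two time-independent lemmas.

\begin{lemma}\label{l:between}
Let $W$ be stationary in $\R^{n+1}$ with density ratios at most $\Lambda$, and let $Z$ be a static set disjoint from $\spt W$. There is a varifold in $U_1$ of class $\St$, with mass at most $C(n,\Lambda)$, whose support is disjoint from $Z\cup\spt W$ and meets every path in $U_1$ from $Z$ to $\spt W$.
\end{lemma}

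\begin{proof}
Let $E_c=\{\dist(\cdot,\spt W)<c\}$. By monotonicity, $|E_c\cap U_2|\le Cc$. By the coarea formula, we can choose a small $c$ such that $\clos E_c\cap B_2$ misses $Z$ and $E_c$ has perimeter at most $C$ in $U_2$.

The set $X=Z\cup\spt W$ is static. Add $|x|^2$ to a fine mollification of $\dist(\cdot,X)^{-n}$ and take a high regular sublevel set. By Lemma \ref{l:static}(c), this gives a smooth strictly mean convex open set $\Omega\supset\pa E_c\cap B_2$ whose closure misses $X$.

Minimize the perimeter in $U_2$ among sets which agree with $E_c$ outside $\Omega\cap U_1$. In $U_1$, the boundary of a minimizer minimizes area under small deformations which push $\pa\Omega$ inwards. Such a varifold cannot touch a strictly mean convex boundary \cite[Theorem 1]{Wh10}. So it lies in $\Omega$ and is locally area minimizing. The minimizer has density $1$ on $\spt W$ and density $0$ on $Z$, which gives the separation.
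\end{proof}

Let $Z$ be static. We say that $W$ is \emph{stable along $Z$} if $W=W_1+W_2$, where $W_1\in\St$, $\spt W_1\subset Z$ and $\spt W_2\cap Z=\emptyset$.

\begin{lemma}\label{l:elliptic}
There is $\delta=\delta(n,\Lambda)\in(0,1)$ with the following property. Let $W$ be stationary in $\R^{n+1}$, with density ratios at most $\Lambda$, and $2\delta$-symmetric in $U_{1/\delta}$. Suppose that $W$ is stable along a static set $Z\ni0$. Then there is a disc of radius $10$ centered at $0$, with slope at most $1/20$, which is either disjoint from $\spt W$ or an open subset of it.
\end{lemma}

\begin{proof}
Take counterexamples $W^i,Z^i$ with $\delta=1/i$. Apply Lemma \ref{l:between} in $U_i$ to $W^i_2$ and $Z^i$, and add the result to $W^i_1$. This gives a varifold $Y^i\in\St$ in $U_i$ with two properties. Its support meets every path in $U_i$ from $0$ to $\spt W^i$. Each component of its support is either disjoint from $\spt W^i$ or open in it.

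After scaling by $1/i$, $W^i$ and $Y^i$ subconverge in $U_1$ to a symmetric cone $\bC$ and to some $Y\in\St$ with $0\in\spt Y$. By (F3), near each regular point $\spt Y$ is a smooth limit of graphs which $W^i$ does not cross. Hence $\bC$ does not cross it either. By (F1), $\Sigma:=\spt\bC\cap\Reg Y$ is a union of components of $\Reg Y$ and is open in $\spt\bC$. By (F2), $\bC-\bC\mres\Sigma$ is stationary and its support misses $\spt Y$. Since $\spt\bC\cap U_1$ is connected and contains $0$, we get $\bC=\bC\mres\Sigma\in\St$ in $U_1$. Thus $\bC$ is flat. By (F2) again, the support of $Y-Y\mres\Sigma$ misses $\spt\bC$, so $Y$ is flat near $0$.

We scale back and use (F3). For some $c>0$, in suitable coordinates, $\spt Y^i$ consists in $D_{ci}\times(-ci,ci)$ of finitely many disjoint minimal graphs with slopes tending to zero. If one of them contains $0$, it gives the required disc. Otherwise $0$ lies in a component of their complement, and this component misses $\spt W^i$. Translate vertically the graph which is vertically nearest to $0$ until it passes through $0$. By Harnack's inequality, the gap between two consecutive graphs is constant on $D_{10}$ up to a factor $1+o(1)$. So over $D_{10}$ the translate stays in that component, and it gives the required disc.
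\end{proof}

This fixes $\delta$. The next definition describes the situation reached in the inductive step.

\begin{definition}\label{d:adm}
Let $R_j,T_j\to\infty$. A sequence of stationary varifolds $V_j\to W$ in $U_{R_j}$, with density ratios at most $\Lambda$, and of receding set flows $\K^j$ in $U_{R_j}\times[0,2T_j]$ is \emph{admissible} if:
\begin{itemize}
\item[(a)] $\dist(\spt V_j,K^j_0)\ge a_j>0$, where $\log(2+1/a_j)=o(T_j)$;
\item[(b)] whenever $s\le1/2$ is fixed and, along a subsequence, $y_j\in K^j_{T_j}$ is bounded and $V_j$ is $\delta$-symmetric in $U_{s/\delta}(y_j)$, the point $y_j$ is $s$-free for large $j$.
\end{itemize}
We denote by $Z$ the limit set of the flows $t\mapsto K^j_{T_j+t}$.
\end{definition}

\begin{lemma}\label{l:structure}
For an admissible sequence, $W$ is stable along $Z$.
\end{lemma}

\begin{proof}
The set $Y=Z\cap\spt W$ is static, by Lemma \ref{l:near} with $b_j=1$.

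Let $z\in Y$, and suppose that $W$ is $\delta$-symmetric in $U_{s/\delta}(z)$ for some $s\le1/2$. By (b), $z$ is a limit of $s$-free points. The corresponding discs subconverge to a disc through $z$ which $W$ does not cross in $U_s(z)$. By (F1), $z\in\Reg W$. It follows from (F4) that $\dim_\Ha(Y\cap\Sing W)\le n-7$.

By (F5), $\Sigma:=Y\cap\Reg W$ is a union of components of $\Reg W$. It is stable by Proposition \ref{p:stable}. We claim that it is dense in $Y$. The points $z\in Y$ touched by an open ball disjoint from $Y$ are dense in $Y$. At such a point, blow up $Y$ and $W$ together. By Lemma \ref{l:static}(b), the limit of $Y$ contains a hyperplane. At almost every point of this hyperplane, the limit of $W$ has a flat tangent cone. So $W$ is $\delta$-symmetric in small balls centered at points of $Y$ arbitrarily close to $z$. These points belong to $\Sigma$, which proves the claim.

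By (F2), $W_1=W\mres\Sigma$ is stationary, so it lies in $\St$ and has support $Y$. The support of $W-W_1$ can meet $Y$ only in $\Sing W$. By (F2) it misses $Y$, and therefore it misses $Z$.
\end{proof}

\begin{lemma}\label{l:glue}
Consider an admissible sequence with $0\in K^j_{2T_j}$. Suppose that a disc $\Sigma$ of radius $10$ centered at $0$, with slope at most $1/20$, is an open subset of $\spt W$. Then $0$ is $1$-free for $V_j$, for infinitely many $j$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the graph of $\varphi$. Choose $\theta>0$ such that $W$ equals $\Sigma$, with some multiplicity $k$, near the closure of $O=\{|x'|<9,\ |x_{n+1}-\varphi(x')|<\theta\}$. We restrict everything to $O$. Then $\Gamma_j:=\spt V_j\subset\{|x_{n+1}-\varphi|<\theta_j\}$, for some $\theta_j\to0$ with $\theta_j\ge a_j$. Put $K=K^j_{T_j}\cap\{|x'|<8\}$. Throughout, $j$ is large.

\emph{Step 1: small graphs.} There is $\rho\in(0,1/8)$ such that each $y\in K$ lies on a minimal graph $\sigma_y\colon D_{8\rho}(y')\to\R$ disjoint from $\Gamma_j$, with $\nabla(\sigma_y-\varphi)\to0$ uniformly. Indeed, if $|y_{n+1}-\varphi(y')|\ge\theta_j$, we take a vertical translate of $\varphi$. The remaining points are $s$-free for a fixed small $s$, by (b), and their discs converge to pieces of $\Sigma$ by (F1).

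The part of $V_j$ below $\sigma_y$ is stationary over $D_{8\rho}(y')$. By compactness and the constancy theorem, it is $o(1)$-close to $\Sigma$ with some multiplicity $\iota(y)\in\{0,\dots,k\}$.

\emph{Step 2: ordering.} Let $y,z\in K$ with $|y'-z'|\le2\rho$. Suppose that some point of $\Gamma_j$ over $D_{2\rho}(y')$ lies above $\sigma_y$ and below $\sigma_z$. We claim that $\sigma_y<\sigma_z$ on $D_{3\rho}(y')$ and that $\iota(y)<\iota(z)$. The same holds with all inequalities reversed.

The part $V_j'$ of $V_j$ above $\sigma_y$ and below $\sigma_z$ is stationary over $D_{6\rho}(y')$, and it subconverges to a positive multiple of $\Sigma$. Suppose that the two graphs meet at a point $x_j$ over $D_{3\rho}(y')$. Then $s_j=\dist(x_j,\spt V_j')$ is positive and tends to zero. After a dilation by $1/s_j$ about $x_j$, both graphs converge to the same hyperplane. So $V_j'$ converges to a non-zero stationary varifold which lies in this hyperplane and misses $U_1$. This contradicts the constancy theorem. Hence the graphs are ordered, and $\iota(z)-\iota(y)$ is the multiplicity of the limit of $V'_j$.

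Two consequences follow. First, if $\iota(y)=\iota(z)$, then $\sigma_y$ and $\sigma_z$ divide $\Gamma_j$ in the same way over $D_{2\rho}(y')$. Second, $\iota$ is locally constant on $K$. Indeed, fix $j$ and suppose that $z\to y$ with $\iota(z)\ne\iota(y)$. Then the graphs enclose a point of $\Gamma_j$ over $D_{2\rho}(y')$, so they are ordered. Harnack's inequality gives $\sigma_z\to\sigma_y$ uniformly on $D_{2\rho}(y')$. This is impossible, because the graph of $\sigma_y$ misses $\Gamma_j$.

\emph{Step 3: a global splitting.} Passing to a subsequence and reflecting if necessary, we may assume that $\iota(0)=\iota_0\ge1$ for all $j$. By Step 2, the sets
\[
K^*_t:=K^j_{T_j+t}\cap\{y\in K:\iota(y)=\iota_0\}
\]
form a receding set flow over $D_8$. They lie above $\varphi-\theta_j$.

If $\iota_0=k$, put $\Gamma^-=\Gamma_j$ and $\Gamma^+=\emptyset$. In this case, by monotonicity, no point of $\Gamma_j$ over $D_\rho(y')$ lies above $\sigma_y$ for $y\in K_0^*$.

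If $\iota_0<k$, then $K_0^*$ also lies below $\varphi+\theta_j$. Along any subsequence, the limit set of the flows $K_t^*$ is a static subset of $\Sigma$ containing $0$. By (F5), it is all of $\Sigma$ over $D_8$. Hence the balls $D_\rho(y')$, $y\in K^*_0$, cover $D_7$. By Step 2, the corresponding graphs consistently divide $\Gamma_j$ over $D_7$ into a lower part $\Gamma^-$ and an upper part $\Gamma^+$.

In both cases $\Gamma^\pm$ are static over $D_7$. On each vertical line, $\Gamma^-$ lies below $\Gamma^+$, and $K_0^*$ lies between them at distance at least $a_j$ from both.

\emph{Step 4: a large graph.} Consider the union of $\Gamma^-$ with the graph of $\varphi-3\theta_j$. On each vertical line it lies strictly below the union of $\Gamma^+$, $K^*_0-\frac{a_j}2e_{n+1}$ and the graph of $\varphi+3\theta_j$. So there is a smooth function on $\clos D_6$ whose graph lies strictly between these two sets.

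Evolve this function by graphical mean curvature flow with fixed boundary values \cite{Hui} for a unit time, and call the result $w_-$. By comparison, and because $K_t^*$ recedes, $w_-$ lies strictly above $\Gamma^-$, and strictly below $\Gamma^+$ and $K^*_t-\frac{a_j}2e_{n+1}$ for all $t\ge1$. Also $|w_--\varphi|\le3\theta_j$. By interior estimates \cite{CM}, $w_-\to\varphi$ smoothly on $\clos D_5$.

Let $\sigma_-$ solve the minimal surface equation in $D_5$ with boundary values $w_-$. Then $\sigma_-\to\varphi$ in $C^2(\clos D_5)$, and $\sigma_-$ strictly separates $\Gamma^-$ from $\Gamma^+$ by (F5). For suitable constants $C$ and $M$, the function $g=C-e^{Mx_1}$ satisfies $g\ge1$ and $\mathcal Lg\le-1$, where $\mathcal L$ is the linearization at $\sigma_-$ of the graphical flow operator. Hence $\sigma_--ce^{-\lambda(t-1)}g$ is a strict subsolution for $t\ge1$, with small $c,\lambda>0$ independent of $j$. It lies below $w_-$ on the parabolic boundary. By comparison it lies below $K^*_t-\frac{a_j}2e_{n+1}$. As $0\in K^*_{T_j}$, condition (a) gives
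\[
\sigma_-(0)\le-a_j/2+Ce^{-\lambda T_j}<0 .
\]

If $\iota_0=k$, the graph of $\sigma_--\sigma_-(0)$ shows that $0$ is $1$-free. Otherwise, the reflected construction gives $w_+$ and $\sigma_+$ which separate $\Gamma^-$ from $\Gamma^+$, with $\sigma_+(0)>0$. The minimal graphs with boundary values $(1-\tau)w_-+\tau w_+$, $0\le\tau\le1$, are $C^1$-close to $\varphi$ and miss $\Gamma_j$ by (F5). One of them passes through $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sheet}]
Take counterexamples with $L=j\to\infty$. In each of them, put $\tau(s)=s^2\log(2+s/a)$, so that $\tau(s/2)\le\tau(s)/4$. Call a triple $(y,t,s)$ \emph{bad} if it satisfies the hypotheses of the theorem but not its conclusion. Bad triples have $s\ge a$.

Given a bad triple, suppose that there is another one $(\tilde y,\tilde t,\tilde s)$ with
\[
\tilde s\le s/2,\qquad|\tilde y-y|\le Ls/2,\qquad t-L\tau(s)/2\le\tilde t\le t .
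\]
Then replace the first by the second. This process stops after finitely many steps. Note that the displayed conditions already imply $U_{L\tilde s}(\tilde y)\subset U_{Ls}(y)$ and $\tilde t\ge L\tau(\tilde s)$.

For the last triple, restrict the flow to $[t-L\tau(s)/2,t]$, translate $y$ to $0$ and rescale so that $s=1$. We obtain an admissible sequence with $0\in K^j_{2T_j}$, in which $0$ is never $1$-free. By Lemma \ref{l:structure}, Lemma \ref{l:elliptic} applies to the limit $W$ and provides a disc. If this disc misses $\spt W$, then $0$ is $1$-free for large $j$. Otherwise Lemma \ref{l:glue} applies. Both cases give a contradiction.
\end{proof}

\section{A height estimate}\label{s:height}

The next result is a Harnack inequality which holds for all sheets of $V$ at once. Its proof combines Moser's logarithmic estimate with the point selection argument of Krylov and Safonov.

\begin{proposition}\label{p:height}
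There are $\kappa\in(0,1/100)$ and $C_1$, depending on $n$ and $\Lambda$, with the following property. Let $V$ be stationary in $U_{20r}(z)$ with density ratios at most $\Lambda$. Let $z\in\spt V$, $0<h\le r$, and
\[
\Theta_V(z,h)\ge\Theta_V(z,10r)-\kappa .
\]
Let $\Sigma$ be a disc of radius $r/\kappa$, disjoint from $\spt V$, whose center lies in $B_h(z)$. Then $\dist(\cdot,\Sigma)\le C_1h$ on $\spt V\cap U_{5r}(z)$.
\end{proposition}

\begin{proof}
Let $r=1$, let $\Sigma$ be the graph of $\sigma$, and put $v=|x_{n+1}-\sigma(x')|$. This function is smooth and positive near $\spt V$. Interior estimates give $|D^2v|\le C\kappa$. Moreover $\tr_SD^2v=0$ when $S$ is tangent to a level set of $v$. Write $\nabla$ and $\Delta$ for the gradient and for the trace of the Hessian along the tangent planes of $V$. Then
\[
|\Delta v|\le C\kappa|\nabla v| .
\]
It follows that $w=(b-v)_+^2$ and $w=(v-b)_+^2$ satisfy $\Delta w\ge-C\kappa^2w$, for every $b$. By the mean value inequality \cite[\S\S17--18]{Sim},
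\begin{equation}\label{e:mv}
\rho\mapsto e^{C\kappa^2\rho}\rho^{-n}\int_{U_\rho(x)}w\,d\|V\|\quad\mbox{is non-decreasing.}
\end{equation}
Also $\Delta\log v\le C\kappa|\nabla\log v|-|\nabla\log v|^2$. Testing with a cut-off gives
\begin{equation}\label{e:log}
\int_{U_\rho(x)}|\nabla\log v|^2\,d\|V\|\le C\rho^{n-2}\qquad\mbox{for }x\in U_6(z),\ \rho\le1 .
\end{equation}

Let $b=h/\kappa$. Since $v\le3h$ in $U_h(z)$, \eqref{e:mv} and the density assumption yield
\[
\int_{U_{10}(z)}(1-v/b)_+^2\,d\|V\|\ge\|V\|(U_{10}(z))-C\kappa .
\]
Therefore
\begin{equation}\label{e:small}
\|V\|(\{v\ge b\}\cap U_{10}(z))\le C\kappa .
\end{equation}

We claim that there is $\gamma=\gamma(n,\Lambda)>0$ with the following property: if $x\in\spt V\cap U_6(z)$ and $v(x)=Mb$ with $M\ge4$, then $v>2Mb$ somewhere in $\spt V\cap U_s(x)$, where $s=M^{-\gamma}$. Suppose not. Then \eqref{e:mv}, applied to $(v-Mb/2)_+^2$, gives $\|V\|(\{v\ge Mb/2\}\cap U_s(x))\ge c_0s^n$ with $c_0=c_0(n)>0$. Put
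\[
g=\min\Big\{1,\frac{(\log(v/b))_+}{\log(M/2)}\Big\}.
\]
The weighted monotonicity formula \cite[\S18]{Sim} and \eqref{e:log} give
\[
\int_{U_1(x)}g\,d\|V\|\ge c_0-\int_s^1\rho^{-n}\int_{U_\rho(x)}|\nabla g|\,d\|V\|\,d\rho\ge c_0-C\gamma .
\]
For small $\gamma$ and $\kappa$, this contradicts \eqref{e:small}.

Choose $M_0\ge4$ with $\sum_{i\ge0}(2^iM_0)^{-\gamma}<1$. If $v\ge M_0b$ at a point of $\spt V\cap U_5(z)$, repeated use of the claim shows that $v$ is unbounded in $U_6(z)$, which is absurd.
\end{proof}

\section{Proof of Theorems \ref{t:access} and \ref{t:main}}\label{s:proof}

Let $0$ be an accessible singular point of $V$. Let $Q$ be its density, $\Gamma=\spt V$ and $\Lambda=Q+1$. We work in a ball about $0$ in which all density ratios are at most $\Lambda$. We may assume that the flows $\K^j$ recede. Indeed, the sets $\bigcup_{t\le s\le T}K^j_s$ form a closed union of time translates of $\K^j$, hence a set flow, and they miss $\Gamma$.

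\subsection{Step one: choice of the times}
Let $\ell_j(t)=-\log\dist(0,K^j_t)$. This function is finite and non-increasing on $[0,T]$, and $\ell_j(T)\to\infty$. Put $t_0=T$ and $t_{k+1}=t_k-\ell_j(t_k)^{-1/2}$, and stop as soon as $\ell_j(t_{k+1})\le2\ell_j(t_k)$. Until then $\ell_j$ doubles at each step. So all these times exceed $T-4\ell_j(T)^{-1/2}>0$, and the process stops.

We translate time and drop the index $j$. We now have a sequence $\ell\to\infty$ and receding flows on $[0,\tau]$ such that
\begin{equation}\label{e:slow}
\tau=\ell^{-1/2},\qquad\dist(0,K_0)\ge e^{-2\ell},\qquad\dist(0,K_\tau)=e^{-\ell}.
\end{equation}
Set $r=\ell^{-4/5}$ and $J_\ell=[e^{-\ell/2},r]$.

\subsection{Step two: stable tangent cones}
Proposition \ref{p:spread} applies at the origin at all small scales. Start from the radius $e^{-2\ell}/2$ and double it until it exceeds $\ell^{-1/3}$. This takes at most $C\ell$ steps and a total time $C\ell^{-2/3}\le\tau/4$. Hence
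\begin{equation}\label{e:lower}
\ud(0,\ell^{-1/3},\tau/4)\ge a:=e^{-C\ell}.
\end{equation}

Let $\bC$ be a tangent cone obtained along scales $s\in J_\ell$. Restrict to $U_{\ell^{-1/3}}\times[\tau/4,\tau]$ and rescale parabolically by $1/s$. The time interval then has length at least $\frac34\ell^{11/10}$, which is much larger than $\log(1/a)$. So Definition \ref{d:adm}(a) holds, and (b) holds by Theorem \ref{t:sheet}. By \eqref{e:slow}, $0\in Z$. Since $\spt\bC$ is connected, Lemma \ref{l:structure} gives
\begin{equation}\label{e:cones}
\bC\in\St\quad\mbox{for every tangent cone obtained along scales in $J_\ell$.}
\end{equation}

\subsection{Step three: these cones are not flat}
Suppose that one of them is flat. Then $Q$ is an integer, and $Q\ge2$ by Allard's theorem \cite{All}. By (F3), the non-flat cones in \eqref{e:cones} stay at a positive distance from the flat ones. The rescalings of $V$ depend continuously on the scale. Hence, along a subsequence, the rescalings at scale $r$ also converge to a flat cone.

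Let $C_0,\delta,L,\kappa,C_1$ be the constants of the previous sections. Fix $\eta>0$ with $2\eta\le\min\{\kappa,1/C_0\}$, so small that the following holds.
\begin{itemize}
\item[(S)] Let $x\in\Gamma$, and suppose that $Q-\eta\le\Theta_V(z,\eta r)\le\Theta_V(z,r/\eta)\le Q+\eta$ for all $z\in\Gamma\cap B_r(x)$. Then $V$ is $\delta$-symmetric in $U_{r/(\kappa\delta)}(y)$ for all $y$ within distance $\eta r$ of $\Gamma\cap B_r(x)$.
\end{itemize}
This is possible by compactness. A rescaled limit as $\eta\to0$ is a cone about each point of its support in the unit ball, and so it is flat.

Next choose $r_0$ such that $\Theta_V(x,\rho)\le Q+\eta$ for $x\in U_{r_0}$ and $\rho\le r_0$. Let $M$ be a large constant, independent of $\ell$. For $0\le i\le i_*:=\lfloor r_0/(2r)\rfloor$, put
\[
h_i=M^ie^{-\ell},\qquad a_i=M^{-i}a,\qquad t_i^-=\tau/4+Mir^2,\qquad t_i^+=\tau-Mir^2 .
\]
Since $i_*\le C\ell^{4/5}$, for large $\ell$ we have
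\begin{equation}\label{e:budget}
h_i\le e^{-\ell/2},\qquad a_i\ge e^{-C\ell},\qquad t_i^+-t_i^-\ge\tau/2,\qquad r^2\ell=o(\tau).
\end{equation}
Call $x\in\Gamma\cap B_{ir}$ \emph{$i$-good} if:
\begin{itemize}
\item[(G1)] $\Theta_V(x,h_i)\ge Q-\eta$;
\item[(G2)] $\ud(x,r,t_i^-)\ge a_i$;
\item[(G3)] there are $z\in\Gamma\cap B_r(x)$ and $y\in K_{t_i^+}\cap B_{h_i}(z)$ such that $\Theta_V(z,h_i)\ge Q-\eta$ and $V$ is $\delta$-symmetric in $U_{r/(\kappa\delta)}(y)$.
\end{itemize}
The origin is $0$-good, by \eqref{e:slow}, \eqref{e:lower} and the flatness at scale $r$.

\smallskip
\emph{Claim. If $M$, and then $\ell$, are large enough, $i<i_*$ and $x$ is $i$-good, then every $\tilde x\in\Gamma\cap U_r(x)$ is $(i+1)$-good.}
\smallskip

In the proof, $C$ does not depend on $M$, $i$ or $\ell$. By (G1), Proposition \ref{p:spread} applies at $x$ at all scales comparable to $r$. A bounded number of applications gives
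\[
\ud(x,2Lr/\kappa,t_i^-+Cr^2)\ge a_i/C .
\]
This implies (G2) for $\tilde x$. By \eqref{e:budget}, it also allows us to apply Theorem \ref{t:sheet} at $y$, with $s=r/\kappa$, on the interval $[t_i^-+Cr^2,t_i^+]$. We obtain a disc $\Sigma$ of radius $r/\kappa$, centered at $y$ and disjoint from $\Gamma$. By Proposition \ref{p:height},
\begin{equation}\label{e:thin}
\dist(\cdot,\Sigma)\le C_1h_i\qquad\mbox{on }\Gamma\cap U_{5r}(z).
\end{equation}

Let $\tilde z\in\Gamma\cap B_{3r}(z)$. By \eqref{e:thin}, compactness and the constancy theorem, there is $\eps=\eps(n,\Lambda,\eta)>0$ such that, for $h_i/\eps\le\rho\le\eps r$, the ratios $\Theta_V(\tilde z,\rho)$ and $\Theta_V(\tilde z,2\rho)$ are within $\eta$ of the same integer. This integer is therefore independent of $\rho$. To identify it, rescale by $1/r$ about $z$ and let $\ell\to\infty$. By \eqref{e:thin}, any limit in $U_5$ is a constant multiple of a smooth graph. The multiple is $Q$, because $|\Theta_V(z,\rho)-Q|\le\eta$ for $h_i\le\rho\le r$. So the integer is $Q$ for large $\ell$. If $M\ge1/\eps$, we conclude that
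\begin{equation}\label{e:dense}
\Theta_V(\tilde z,h_{i+1})\ge Q-\eta\qquad\mbox{for all }\tilde z\in\Gamma\cap B_r(\tilde x)\subset B_{3r}(z).
\end{equation}

In particular (G1) holds for $\tilde x$, and Proposition \ref{p:spread} applies there. It gives
\[
h_i\ge\ud(\tilde x,2r,t_i^+)\ge C_0^{-1}\min\{\ud(\tilde x,r,t_i^+-C_0r^2),r\}.
\]
If $M\ge C_0$, there are thus $\tilde z\in\Gamma\cap B_r(\tilde x)$ and $\tilde y\in K_{t_{i+1}^+}$ with $|\tilde y-\tilde z|\le h_{i+1}$. By \eqref{e:dense} and (S), they satisfy (G3). The claim is proved.

\smallskip
Let $A_0=\{0\}$, $A_{i+1}=\{x\in\Gamma:\dist(x,A_i)<r\}$ and $\mu_i=\|V\|(A_i)$. Then $\mu_1\ge\omega_nr^n$. The Michael--Simon inequality \cite[Theorem 18.6]{Sim}, applied to $(1-\dist(\cdot,A_i)/r)_+$, gives
\[
\mu_i^{(n-1)/n}\le C(\mu_{i+1}-\mu_i)/r .
\]
Hence $\mu_{i+1}^{1/n}\ge\mu_i^{1/n}+cr$, and $\mu_{i_*}\ge cr_0^n$. By the claim, every $x\in A_{i_*}$ satisfies $\Theta_V(x,r)\ge Q-\eta\ge3/2$. But $V$ has density one almost everywhere, so
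\[
\|V\|\big(\{x\in U_{r_0}:\Theta_V(x,r)\ge3/2\}\big)\to0\qquad\mbox{as }r\to0 .
\]
This contradiction shows that no cone in \eqref{e:cones} is flat.

\subsection{Conclusion}
We have found a non-flat tangent cone in $\St$ at each point of $\cA$. Such cones do not exist for $n\le6$, so $\cA$ is then empty.

Let $n\ge7$ and $x\in\cA$. The cones in \eqref{e:cones} are not symmetric. By compactness there is $\eps>0$ such that, for all large $\ell$ in the sequence attached to $x$, $V$ is $\eps$-symmetric in $U_s(x)$ for no $s\in J_\ell$. By countable stability of the Hausdorff dimension, we may fix $\eps$ and restrict $x$ to a compact set.

Fix $\theta\in(0,1)$. Let $X_k$ consist of the points of $\Gamma$ in this compact set at which $V$ is $\eps$-symmetric at no radius in $[2^{-k},2^{-\theta k}]$. For large $\ell$, the interval $J_\ell$ contains such an interval, with $k$ comparable to $\ell$. So each point under consideration belongs to infinitely many $X_k$. By (F4), for large $k$ the set $X_k$ is covered by $C\,2^{k\theta(n+1)}2^{k(n-7)}$ balls of radius $2^{-k}$. Hence $\limsup_kX_k$ has dimension at most $n-7+\theta(n+1)$. Letting $\theta\to0$ proves Theorem \ref{t:access}.

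For Theorem \ref{t:main}, take the flow of Proposition \ref{p:flow}, and let $\cA$ be the set of accessible singular points of $\Gamma_0$. Then (i), (ii) and (iii) hold. Suppose that $\|V_t\|(U)=\|V_0\|(U)$ for some $t>0$. By \eqref{e:diss}, $h=0$ at almost all times in $[0,t]$, so $\|V_t\|\le\|V_0\|$ by \eqref{e:brakke}. The two measures have the same total mass, so they coincide. Then $\spt V_t=\Gamma_0$, and (ii) gives $\Sing\Gamma_0=\cA$. This proves (iv). \qed

\end{document}
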